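\documentclass[a4paper, 11pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage[english]{babel}

\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Non-Uniqueness after Blow-up for Dyadic and Averaged Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

% 35Q30; 76D03; 35A02

\begin{abstract}
We study unforced, energy preserving dyadic models with four unknowns per
shell. For every supercritical dissipation we find an open set of
nonlinearities and an open set of regular initial conditions for which the
Cauchy problem has a continuum of Leray-Hopf solutions. As a consequence,
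Leray-Hopf solutions with Schwartz data are not unique for an averaged
three-dimensional Navier-Stokes equation in the sense of Tao.
\end{abstract}

\section{Introduction}

The dyadic model goes back to Desnyansky and Novikov \cite{DN} and to Katz and
Pavlovi\'c \cite{KP}. It imitates the exchange of energy between the Fourier
shells of a fluid by the system
\begin{equation}\label{eq:KP}
\frac{d}{dt}X_n+\nu k_n^{\gamma}X_n=k_{n-1}X_{n-1}^2-k_nX_nX_{n+1},\qquad n\geq0,
\end{equation}
where $k_n=\lambda^n$, $\lambda>1$, $\nu\geq0$ and $X_{-1}=0$. The energy is
supercritical when $\gamma<1$, and $\gamma=4/5$ gives the scaling of the
three-dimensional Navier-Stokes equations. We refer to \cite{CDF} for a survey
and to \cite{Che,BMR,Zha} for blow-up and regularity.

For $\nu=0$ and $\lambda\leq2$, Barbato, Flandoli and Morandin \cite{BFM} proved
that a positive initial condition in $l^2$ determines the solution for all
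times, although the solution blows up. The restriction on $\lambda$ was removed
in \cite{BM}. These proofs rely on a sign, which a fluid does not have. One
would like to know whether locality, scaling and the energy inequality are
enough to determine what follows a blow-up. We prove that they are not.

We take four unknowns per shell, $X_n=(a_n,b_n,w_n,v_n)\in\R^4$, and consider
\begin{equation}\label{eq:model}
\frac{d}{dt}X_n+\nu k_n^{\gamma}X_n=B_n(X),\qquad n\geq0,\qquad X(0)=x.
\end{equation}
We write $H=l^2(\mathbb N;\R^4)$, with norm $\|\cdot\|$, and
$\|X\|_{H^m}^2=\sum_nk_n^{2m}|X_n|^2$.

\begin{definition}\label{def:Q}
The space $\mathcal Q$ consists of the nonlinearities
\[
B_n(X)=k_nQ_n(X_n,X_{n+1})+k_{n-1}\widetilde Q_{n-1}(X_{n-1},X_n),
\]
where $\widetilde Q_{-1}=0$ and, for $n\geq0$, the maps
$Q_n,\widetilde Q_n:\R^4\times\R^4\to\R^4$ are homogeneous quadratic polynomials
with uniformly bounded coefficients, such that
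\begin{equation}\label{eq:cancel}
p\cdot Q_n(p,q)+q\cdot\widetilde Q_n(p,q)=0\qquad\forall p,q\in\R^4.
\end{equation}
We identify $B$ with its coefficients, and $\|B\|$ is their supremum norm. We
call $B$ \emph{scale invariant} if $Q_n$ and $\widetilde Q_n$ do not depend on
$n\geq0$.
\end{definition}

\begin{definition}\label{def:LH}
A \emph{solution} is a function $X:[0,\infty)\to H$ with $C^1$ components which
satisfies (\ref{eq:model}). It satisfies the \emph{weak energy inequality} if
\begin{equation}\label{eq:energy}
\|X(t)\|^2+2\nu\int_s^t\|X\|_{H^{\gamma/2}}^2\leq\|X(s)\|^2\qquad\forall t\geq s
\end{equation}
holds for $s=0$. For $\nu>0$ it is a \emph{Leray-Hopf solution} if
(\ref{eq:energy}) holds for $s=0$ and for almost every $s>0$.
\end{definition}

For $\nu>0$, Leray-Hopf solutions exist for every $x\in H$. If $\gamma\geq1$ they
are unique, by the argument used for two-dimensional fluids; see \cite{Fil} for
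the case of (\ref{eq:KP}).

To our knowledge, all previous examples of non-unique Leray-Hopf solutions, for
viscous dyadic models or for the Navier-Stokes equations in $\R^3$, use a force
or a rough initial condition. Forces are used in \cite{FK} for (\ref{eq:KP}) and
in \cite{ABC} for Navier-Stokes. The examples of \cite{HWY,HQSZ}, which follow
the conditional result of \cite{JS}, start from data outside $L^3$. The closest
result to ours is due to Palasek \cite{Pal1}. He proves unforced non-uniqueness
for the Obukhov model with large $\lambda$, from finely tuned data of critical
regularity, and remarks that this carries over to an averaged Navier-Stokes
equation.

From regular data, uniqueness can fail only after a blow-up. Blow-up with the
three-dimensional scaling was obtained for a shell model by Tao \cite{Tao}; see
\cite{Pal2,CDP} for recent work. Numerical evidence of non-uniqueness after
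blow-up, in an inviscid shell model, is given in \cite{Mai}.

Our main result says that this loss of uniqueness occurs in the whole
supercritical range, and that it survives perturbations of both the datum and
the equation. Let $\bar x$ be the state with $b_0=1$ and all other components
zero.

\begin{theorem}\label{th:main}
Let $\lambda>1$ and $0<\gamma<1$. There are a scale invariant $B^0\in\mathcal Q$
and constants $\delta,c>0$ with the following property. If
\begin{equation}\label{eq:hyp}
B\in\mathcal Q,\qquad\|B-B^0\|\leq\delta,\qquad\|x-\bar x\|_{H^2}\leq\delta,
\qquad\nu\leq\delta,
\end{equation}
and $\nu>0$, then there are a time $T\in(0,\infty)$ and a continuum of distinct
Leray-Hopf solutions of (\ref{eq:model}) such that:
\begin{enumerate}
\item[(i)] they coincide on $[0,T]$, satisfy the energy equality there, and are
continuous in $H$ at every $t\leq T$;
\item[(ii)] on $[0,T)$ they are locally bounded in every $H^m$ that contains $x$,
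and they are unbounded in $H^1$;
\item[(iii)] two of them, $X^+$ and $X^-$, are different on every interval
$(T,T+h)$, and $\sup_t\|X^+(t)-X^-(t)\|\geq c$.
\end{enumerate}
For $\nu=0$ the same holds with solutions that satisfy the weak energy
inequality.
\end{theorem}

The rescaling $X\mapsto\rho X(\rho\,\cdot)$ turns $\nu$ into $\rho\nu$, so every
viscosity is covered. The constant $c$ does not depend on $\nu\leq\delta$.

The next result concerns the averaged Euler operators of \cite{Tao}, which are
recalled at the end of the paper. We denote by $H^{10}_{\rm df}$ the divergence
free fields in the Sobolev space $H^{10}(\R^3)$.

\begin{theorem}\label{th:averaged}
Let $0<\alpha<5/4$, for instance $\alpha=1$. There are a symmetric averaged Euler
operator $\widetilde B$, with $\langle\widetilde B(u,u),u\rangle=0$, and an open
subset of $H^{10}_{\rm df}$, containing Schwartz fields, such that for every
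$u_0$ in this set the problem
\[
\partial_tu+(-\Delta)^{\alpha}u=\widetilde B(u,u),\qquad u(0)=u_0,
\]
has a continuum of Leray-Hopf solutions.
\end{theorem}

Hence uniqueness from smooth data cannot be deduced from the energy identity and
those estimates on the Euler nonlinearity that are stable under averaging. Both
theorems are about models. They do not decide uniqueness for the true
Navier-Stokes equations, or for (\ref{eq:KP}) with signed data.

The nonlinearity $B^0$ depends on parameters $0<\eps,\kappa\leq1\leq K$. With
\[
\Omega_n=K(k_nv_n+\kappa k_{n+1}v_{n+1})
\]
and $a_{-1}=0$, its four components are
\begin{equation}\label{eq:B0}
\begin{aligned}
B^{0,a}_n&=k_na_n(b_n-b_{n+1})+\eps k_nb_n^2,\\
B^{0,b}_n&=k_{n-1}a_{n-1}^2-k_na_n^2-\eps k_nb_n(a_n+w_n),\\
B^{0,w}_n&=\eps k_nb_n^2-\Omega_nv_n,\\
B^{0,v}_n&=\Omega_nw_n.
\end{aligned}
\end{equation}
We assign the term $k_{n-1}a_{n-1}^2$ to $\widetilde Q_{n-1}$ and all the others
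to $Q_n$. Then (\ref{eq:cancel}) holds.

The pair $(a,b)$ produces the blow-up. For $\eps=0$ and constant $k_n$ it is a
Toda lattice in Flaschka's variables \cite{Fla}, in which a collision hands the
whole of $b_n$ to $b_{n+1}$. The term $\eps k_nb_n^2$ starts each collision after
a delay. This use of a weak source followed by an amplifier, and the induction on
shells in section \ref{sec:blowup}, are taken from \cite{Tao}.

On its way the cascade leaves a positive amount in each $w_n$. The vector
$(w_n,v_n)$ turns with angular velocity $\Omega_n$. It behaves like an upright
domino, which can fall to either side and then pushes domino $n-1$ to the same
side. At time $T$ the row of dominoes has become infinite, and it can be toppled
from infinity in either direction. The idea that errors at arbitrarily small
scales may reach the large ones in finite time is due to Lorenz \cite{Lor}.

\section{Elementary and standard facts}

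To treat both theorems at once, we allow the components to be vectors. Let $H$ be
the orthogonal sum of real Hilbert spaces $H^i_n$, with $n\geq0$ and
$i\in\{a,b,w,v\}$, and fix unit vectors $\psi^i_n\in H^i_n$. Let $A$ be a
self-adjoint operator that leaves each $H_n^i$ invariant and satisfies
$k_n^{\gamma}\leq A\leq2k_n^{\gamma}$ there. For $u\in H$ we denote by $u^i_n$ its
component in $H_n^i$, and we set $X^i_n=\langle u,\psi^i_n\rangle$ and
$X_n=(X_n^i)_i=(a_n,b_n,w_n,v_n)$. The equation is
\begin{equation}\label{eq:abstract}
\frac{d}{dt}u+\nu Au=\sum_{n,i}B^i_n(X)\psi^i_n,\qquad u(0)=x.
\end{equation}
System (\ref{eq:model}) is the case $H^i_n=\R$. In general we put
$\|u\|^2_{H^m}=\sum_{n,i}k_n^{2m}\|u_n^i\|^2$ and $\bar x=\psi^b_0$, and the
dissipation in (\ref{eq:energy}) is $\|A^{1/2}u\|^2$. We shall prove theorem
\ref{th:main} for (\ref{eq:abstract}). From now on $\nu\geq0$, and
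(\ref{eq:hyp}) holds with some $\delta\leq1$.

The \emph{truncated system} of order $M$ is obtained by setting $u^i_n=0$ for
$n>M$ and dropping the corresponding equations. Let
$E_n=\sum_{j\geq n}\sum_i\|u^i_j\|^2$ be the energy from shell $n$ onwards.

\begin{lemma}\label{lem:basic}
The truncated system has a unique global solution, which satisfies
(\ref{eq:energy}) with equality. For $n\leq M$ and $s<t$,
\begin{gather}
\|u^i_n(t)\|\leq\|u^i_n(s)\|+\int_s^t|B^i_n|,\label{eq:norm}\\
\Bigl|\frac{d}{dt}X^i_n-B^i_n\Bigr|\leq4\nu k_n^{\gamma},\label{eq:visc}\\
\frac{d}{dt}E_n\leq Ck_n(|X_{n-1}|+|X_n|)^3,\label{eq:flux}\\
\frac{d}{dt}\|u\|_{H^m}^2\leq C_{m,B}\,\sup_j(k_j|X_j|)\,\|u\|_{H^m}^2.\label{eq:reg}
\end{gather}
The constant $C$ is absolute, and $C_{m,B}$ does not depend on $M$.
\end{lemma}

\begin{proof}
The energy equality follows from (\ref{eq:cancel}). It gives global existence and
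$\|u\|\leq2$. Then (\ref{eq:norm}) follows from $A\geq0$, and (\ref{eq:visc}) from
$\|A\psi^i_n\|\leq2k_n^\gamma$. By (\ref{eq:cancel}) again,
$\frac{d}{dt}E_n\leq2k_{n-1}X_n\cdot\widetilde Q_{n-1}(X_{n-1},X_n)$, and the
coefficients of $\widetilde Q_{n-1}$ are bounded by $2$. Finally, in each cubic
term of $\sum_nk_n^{2m}X_n\cdot B_n$ we bound one factor by its supremum, and get
(\ref{eq:reg}).
\end{proof}

By an \emph{approximation} of order $M$ and angle $\theta$ we mean a solution of
the truncated system in which, at one instant, the pair $(w_{M-1},v_{M-1})$ is
rotated by $\theta$. The part of $u$ orthogonal to $\psi^w_{M-1}$ and
$\psi^v_{M-1}$ is left unchanged. The rotation does not alter any $E_n$, so
approximations satisfy the energy equality and (\ref{eq:flux}).

\begin{lemma}\label{lem:compact}
Every sequence of approximations $u^M$, $M\to\infty$, has a subsequence whose
components converge, locally uniformly in time, to those of a solution $u$ of
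(\ref{eq:abstract}). This solution satisfies the weak energy inequality. If
$\nu>0$ it is a Leray-Hopf solution.
\end{lemma}

\begin{proof}
For fixed $n$ and $M\geq n+2$, the functions $X^M_n$ are uniformly bounded and
uniformly Lipschitz. Along a subsequence they converge for all $n$. By the
variation of constants formula the components of $u^M$ converge in norm, and the
limit solves (\ref{eq:abstract}). By lower semicontinuity, (\ref{eq:energy})
holds for every $s$ such that $u^M(s)\to u(s)$ in $H$. This is true for $s=0$. If
$\nu>0$, then $\int_0^\infty E_n^M\leq2/(\nu k_n^{\gamma})$. So $u^M\to u$ in
$L^2_{\rm loc}([0,\infty);H)$, and along a further subsequence $u^M(s)\to u(s)$
for almost every $s$.
\end{proof}

\section{Blow-up}\label{sec:blowup}

The parameters will be chosen in the order $\eps,\kappa,K,\delta$. In this section
$C$ and the implicit constants depend only on $\lambda$ and $\gamma$, and $o(1)$
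refers to $\eps\to0$. We set
\[
L=\log(1/\eps),\qquad\sigma=(1-\gamma)/2.
\]

\begin{proposition}\label{prop:cascade}
Let $\eps$ be small enough, depending on $\lambda$ and $\gamma$. Let
$\kappa\leq1\leq K$, and let $\delta$ be small enough, depending also on $\eps$
and $K$. Then for every $M\geq2$ there are times $0=t_0<t_1<\dots<t_M$ such that
the solution of the truncated system has the following properties, where $e_0=1$,
$e_n=b_n(t_n)$ for $n\geq1$, and $\omega_n=k_ne_n$:
\begin{gather}
\lambda^{-\sigma}\leq\frac{e_{n+1}}{e_n}\leq\lambda^{\sigma},\qquad
1\leq\omega_n(t_{n+1}-t_n)\leq2L\qquad(n<M),\label{eq:P1}\\
\sup_jk_j|X_j(t)|\leq C\omega_n\qquad(t\leq t_n,\ n\leq M),\label{eq:P2}\\
E_j(t)\leq CLe_j^2\qquad(t\leq t_M,\ j\leq M),\label{eq:P3}\\
\frac{\eps}{4}e_j\leq w_j(t_M)\leq e_j,\qquad|v_j(t_M)|\leq\delta^{1/2}e_j
\qquad(j<M).\label{eq:P4}
\end{gather}
\end{proposition}

We record three consequences of (\ref{eq:P1}):
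\begin{equation}\label{eq:omega}
k_n^{\gamma}\leq k_ne_n^2,\qquad
\lambda^{1/2}\leq\frac{\omega_{n+1}}{\omega_n}\leq\lambda^{3/2},\qquad
t_M-t_n\leq\frac{CL}{\omega_n}.
\end{equation}

\begin{proof}
Let $\eta=\eps^{1/(80\lambda)}$ and $\zeta=\eta^2L$, so that $\eps\leq\eta^2$,
$\zeta=o(\eta)$ and $\zeta L=o(1)$. Let
\[
g(s)=\int_{-\infty}^s\lambda^{-|y|/2}dy,\qquad Y=C_1KL,
\]
with $C_1$ to be fixed in step 2. We require
\begin{equation}\label{eq:delta}
K\delta\leq\eps^5,\qquad\delta e^{Yg(+\infty)}<\delta^{1/2}.
\end{equation}
We construct $t_n$ by induction. Suppose that $t_0,\dots,t_n$ are known and satisfy
(\ref{eq:P1}). Define the weights
\[
\ell_j=e_j\quad(j\leq n),\qquad\ell_j=\lambda^{-2(j-n)}e_n\quad(j>n).
\]
Consecutive weights are comparable, and
\begin{equation}\label{eq:ell}
k_j\ell_j\leq\lambda^{-|j-n|/2}\omega_n.
\end{equation}
When $n$ is replaced by $n+1$, the weight $\ell_j$ is unchanged for $j\leq n$, and
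is multiplied by at least $\lambda^{3/2}$ for $j>n$.

The induction hypothesis is that at time $t_n$:
\begin{enumerate}
\item[(S1)] $|b_n-e_n|\leq\eps e_n$, $|b_{n+1}|\leq\eps e_n$, and
$-\eps^2e_n\leq a_n,w_n\leq\eps^{3/4}e_n$;
\item[(S2)] $\|u^i_j\|\leq\eps^{5/2}\ell_j$ for $j>n$, $i\neq v$,
$(i,j)\neq(b,n+1)$;
\item[(S3)] $|a_j|,|b_j|,|w_j|\leq(2-\lambda^{-(n-1-j)/2})\eta e_j$ for $j<n$;
\item[(S4)] $\|u^v_j\|\leq\delta e^{Yg(n-j)}\ell_j$ for all $j$.
\end{enumerate}
For $n=0$ this follows from (\ref{eq:hyp}). Assume it for some $n<M$, and let
$\tau=\omega_n(t-t_n)$. We follow the solution as long as $\tau\leq2L$, the time
$\tau_2$ defined in step 3 has not been passed, and the following bounds hold:
\begin{enumerate}
\item[(B1)] $|a_n|,|b_n|,|b_{n+1}|\leq2e_n$, $b_n\geq-\eta e_n$, and
$|w_n|,|a_{n+1}|,|w_{n+1}|\leq2\eps^{3/4}e_n$;
\item[(B2)] $|b_{n+2}|\leq\eps e_n$, and $\|u^i_j\|\leq2\eps^{5/2}\ell_j$ for
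$j\geq n+2$, $i\neq v$, $(i,j)\neq(b,n+2)$;
\item[(B3)] $|a_j|,|b_j|,|w_j|\leq3\eta e_j$ for $j<n$;
\item[(B4)] $|v_j|\leq\delta^{1/2}\ell_j$ for all $j$.
\end{enumerate}
These finitely many inequalities are strict at $\tau=0$. We shall show that they
stay strict and that $\tau_2<2L$. By continuity they then hold up to $\tau_2$.

\emph{Step 1: the errors.} By (B1)--(B4) we have $|X_j|\leq C\ell_j$ for all $j$.
Hence
\[
|B_j-B^0_j|\leq C\delta k_j\ell_j^2,\qquad|\Omega_jv_j|\leq CK\delta k_j\ell_j^2.
\]
For $i\neq v$ let $F^i_j$ be $B^{0,i}_j$ without the term $\Omega_jv_j$. By
(\ref{eq:delta}), (\ref{eq:visc}) and the first inequality of (\ref{eq:omega}),
\begin{equation}\label{eq:errors}
\begin{aligned}
B^i_j&=F^i_j+O(\eps^5k_j\ell_j^2)&&\text{for all }j,\\
\frac{d}{dt}X^i_j&=F^i_j+O(\eps^5k_j\ell_j^2)&&\text{for }j\leq n+1.
\end{aligned}
\end{equation}

\emph{Step 2: the components $v_j$.} Put $V_j=\|u^v_j\|/\ell_j$, and use
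$s=n+\tau/(2L)\in[n,n+1]$ as time. We have
$|B^v_j|\leq CKk_j\ell_j^2(V_j+V_{j+1}+\delta)$. By (\ref{eq:norm}) and
(\ref{eq:ell}), if $C_1$ is large enough,
\[
V_j(s)\leq V_j(n)+\frac Y3\int_n^s\lambda^{-|y-j|/2}(V_j+V_{j+1}+\delta)\,dy.
\]
The functions $\bar V_j(s)=\delta e^{Yg(s-j)}$ satisfy the opposite inequality,
because $\delta\leq\bar V_{j+1}\leq\bar V_j$. By (S4) and Gronwall's lemma for
$\max_j(V_j-\bar V_j)^+$, we get $V_j\leq\bar V_j$. So (B4) stays strict, by
(\ref{eq:delta}), and (S4) will hold for $n+1$.

\emph{Step 3: the collision.} Let $a,b,w$ denote $a_n,b_n,w_n$ divided by $e_n$.
Let $\tilde a,\tilde b,\tilde w$ denote $a_{n+1},b_{n+1},w_{n+1}$ divided by $e_n$,
and let $d=b-\tilde b$. With primes for derivatives in $\tau$, (\ref{eq:errors})
and (B1)--(B3) give
\begin{align*}
b'&=-a^2+O(\eta^2),&\tilde b'&=a^2+O(\eta^2),\\
a'&=ad+\eps b^2+O(\eps^5),&
\tilde a'&=\lambda\tilde a(\tilde b+O(\eps))+\lambda\eps\tilde b^2+O(\eps^5),\\
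w'&=\eps b^2+O(\eps^5),&\tilde w'&=\lambda\eps\tilde b^2+O(\eps^5).
\end{align*}
The derivatives of $b+\tilde b$ and of $d^2+2a^2$ are $O(\eta^2)$. Thus by (S1)
\begin{equation}\label{eq:invariants}
b+\tilde b=1+O(\zeta),\qquad d^2+2a^2=1+O(\zeta).
\end{equation}
In particular $|a|\leq1$ and $-C\zeta\leq b,\tilde b\leq1+C\zeta$. Moreover
$|d|\geq9/10$ while $|a|\leq1/4$, so that $d$ cannot change sign in that region.
The motion has four phases.

While $|a|<\eta/2$, (\ref{eq:invariants}) gives $d=1+O(\zeta)$, $b=1+O(\zeta)$ and
$\tilde b=O(\zeta)$. Since $\zeta L=o(1)$, variation of constants yields
\[
a(\tau)=(1+o(1))e^{\tau}\bigl[a(0)+(1+o(1))\eps(1-e^{-\tau})\bigr].
\]
By (S1), $|a|\leq C\eps^{3/4}$ for $\tau\leq1$, and $a\geq\eps e^{\tau}/2$ for
$\tau\geq1$. So this phase ends at a time $\tau_1\in[1,L]$, with $a=\eta/2$.

Next $(\log a)'=d+O(\eps/\eta)\geq1/2$ until $a$ reaches $1/4$. This takes a time
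at most $2\log(1/\eta)$.

Then $d'=-2a^2+O(\eta^2)\leq-1/10$ as long as $a\geq1/4$, so $a$ returns to $1/4$
within a time $30$. At that moment $a'\leq0$. Hence $d\leq C\eps$, and therefore
$d\leq-9/10$.

Finally $(\log a)'\leq-1/2$ until $a=\eta/2$, which again takes a time at most
$2\log(1/\eta)$. We call $\tau_2$ the end of this phase. Then
\[
\tau_2-\tau_1\leq5\log(1/\eta)=\frac{L}{16\lambda},\qquad1\leq\tau_2<2L.
\]
At time $\tau_2$ we have $d=-1+O(\zeta)$, so $b=O(\zeta)$ and
$\tilde b=1+O(\zeta)$. Let $t_{n+1}$ be the value of $t$ that corresponds to
$\tau_2$. Then (\ref{eq:P1}) holds for $n$.

We now bound $\tilde a$, $\tilde w$ and $w$. Since $\tilde b=O(\zeta)$ before
$\tau_1$ and $\tilde b\leq2$ afterwards, the integral of
$\lambda(\tilde b+O(\eps))$ over any subinterval of $[0,\tau_2]$ is at most
$L/8+o(1)$. Its exponential is at most $2\eps^{-1/8}$. By (S2), $\tilde a(0)$ and
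$\tilde w(0)$ are $O(\eps^{5/2})$, and the source $\lambda\eps\tilde b^2$ is
non-negative. Therefore
\[
-C\eps^{5/2-1/8}\leq\tilde a,\tilde w\leq C\eps^{7/8}L.
\]
Also $|w|\leq\eps^{3/4}+C\eps L$. Since $b=1+o(1)$ on $[0,1]$, we have
\begin{equation}\label{eq:deposit}
w_n(t_{n+1})\geq\eps e_n/2.
\end{equation}
Hence (B1) stays strict. At time $t_{n+1}$ we obtain (S1) for $n+1$, apart from the
bound on $b_{n+2}$, and we obtain $|a_n|,|b_n|,|w_n|\leq\eta e_n$.

\emph{Step 4: the shells ahead.} By (B1), (B2) and (\ref{eq:errors}),
$|B^b_{n+2}|\leq C\eps^{3/2}\omega_ne_n$. So (\ref{eq:norm}) and (S2) give
$|b_{n+2}|\leq C\eps^{3/2}Le_n$, which completes (S1). For the other pairs $(i,j)$
in (B2) we have $|B^i_j|\leq C\eps^3k_j\ell_j^2\leq C\eps^3\omega_n\ell_j$. Hence
\[
\|u^i_j\|\leq(\eps^{5/2}+C\eps^3L)\ell_j=(1+o(1))\eps^{5/2}\ell_j.
\]
Thus (B2) stays strict. These weights increase by a factor at least
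$\lambda^{3/2}$, so (S2) holds for $n+1$.

\emph{Step 5: the shells behind.} Let $j<n$. By (B3) and (\ref{eq:errors}), the time
derivatives of $b_j$ and $w_j$ are $O(\eta^2k_je_j^2)$. By (B1) and (B3),
$b_{j+1}\geq-3\eta e_{j+1}$, so also $\frac{d}{dt}|a_j|\leq C\eta^2k_je_j^2$ almost
everywhere. By (\ref{eq:ell}), each of $|a_j|,|b_j|,|w_j|$ increases by at most
\[
C\zeta\lambda^{-(n-j)/2}e_j\leq(\lambda^{1/2}-1)\lambda^{-(n-j)/2}\eta e_j.
\]
The right hand side is the increment of the bound in (S3) from $n$ to $n+1$. So
(B3) stays strict, and (S3) holds for $n+1$. This completes the induction.

\emph{Step 6: conclusion.} The bound $|X_j|\leq C\ell_j$ and (\ref{eq:ell}) give
(\ref{eq:P2}). We have $\ell_j\leq e_j$ for $j\leq M$. So, by (\ref{eq:flux}) and
(\ref{eq:ell}), $E_j$ increases by at most $CL\lambda^{-|j-n|/2}e_j^2$ during
$[t_n,t_{n+1}]$. Summing over $n$ and using $E_j(0)\leq4k_j^{-4}\leq4e_j^2$, we get
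(\ref{eq:P3}).

The upper bounds in (\ref{eq:P4}) follow from (S3) and (S4) with $n=M$. For
$t_{j+1}\leq t\leq t_M$, (\ref{eq:errors}) gives
$\frac{d}{dt}w_j\geq-C\eps^5\omega_je_j$. The lower bound in (\ref{eq:P4}) then
follows from (\ref{eq:deposit}) and (\ref{eq:omega}).
\end{proof}

\section{Non-uniqueness}

We now fix $\eps$ as in proposition \ref{prop:cascade}. In this section constants
may depend on $\lambda,\gamma,\eps$, but not on $\kappa,K,\delta,M,\theta$. We
consider the approximation of order $M$ in which the rotation by
$\theta\in[-1,1]$ takes place at time $t_M$. The numbers $t_n$, $e_n$ and
$\omega_n$ do not depend on $\theta$, and (\ref{eq:P4}) refers to the values just
before the rotation.

After $t_M$ the only control we need on the high shells is the following one.

\begin{lemma}\label{lem:tail}
There are $C_*,c_*>0$ such that
\[
E_j(t)\leq2C_*e_j^2\qquad\text{for }j\leq n\leq M\text{ and }0\leq t\leq t_M+c_*/\omega_n.
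\]
\end{lemma}

\begin{proof}
By (\ref{eq:P3}), $E_j\leq C_*e_j^2$ on $[0,t_M]$ for a suitable $C_*$. The function
$E_0$ does not increase. As long as the claimed bound holds for all $j\leq n$,
(\ref{eq:flux}) gives
\[
\frac{d}{dt}E_j\leq Ck_jE_{j-1}^{3/2}\leq C\omega_ne_j^2\qquad(1\leq j\leq n).
\]
If $c_*$ is small, the claim follows by continuity.
\end{proof}

The constants of this lemma are independent of $K$, because the terms of
(\ref{eq:B0}) that contain $\Omega_n$ move no energy from one shell to another.
For large $K$, the dominoes therefore fall before the other terms can disturb
them.

\begin{lemma}\label{lem:domino}
One can choose $\kappa$, $K$, $\delta$ and a number $R>0$, independently of $M$,
$B$, $x$ and $\nu$, in such a way that for $\theta=\pm1$
\begin{equation}\label{eq:fall}
\pm Kk_n\int_{t_M}^{t_M+R/(K\omega_n)}v_n\,dt\geq\frac13\qquad(0\leq n<M).
\end{equation}
\end{lemma}

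\begin{proof}
We first reduce the motion to a triangular system. Let $R\leq c_*K$, and put
\[
P_n(t)=Kk_n\int_{t_M}^tv_n.
\]
For $n<M$ we use the clock $\tau=K\omega_n(t-t_M)\in[0,R]$. On this interval lemma
\ref{lem:tail} gives $|X_{n-1}|,|X_n|,|X_{n+1}|\leq Ce_n$. In particular
\begin{equation}\label{eq:crude}
|P_{n+1}|\leq CR.
\end{equation}
By (\ref{eq:B0}), (\ref{eq:visc}) and (\ref{eq:omega}), the complex number
$z=w_n+iv_n$ satisfies
\[
\frac{dz}{dt}=i\Omega_nz+O(k_ne_n^2).
\]
The integral of $\Omega_n$ from $t_M$ is $P_n+\kappa P_{n+1}$, and the integral of
the error is $O(e_nR/K)$. Let $r=\eps/4$. By (\ref{eq:P4}), just before the
rotation $z=e_n(r_n+O(\delta^{1/2}))$ with $r_n\in[r,1]$. Since
$dP_n/d\tau=v_n/e_n$, we obtain
\begin{equation}\label{eq:pendulum}
\Bigl|\frac{dP_n}{d\tau}-r_n\sin\vartheta_n\Bigr|\leq C\Bigl(\frac RK+\delta^{1/2}\Bigr),
\end{equation}
where $\vartheta_n=P_n+\kappa P_{n+1}$ for $n<M-1$, and
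$\vartheta_{M-1}=\theta+P_{M-1}+\kappa P_M$. These relations are invariant under a
change of sign of $\theta$ and of all the $P_n$. So it is enough to treat
$\theta=1$.

Next we build a barrier. Let $\Lambda=\lambda^{1/2}$ and, for $\xi\geq1$ and
$\tau>0$,
\[
\varphi(\tau)=e^{-\xi/\tau},\qquad\Phi(\tau)=\varphi(\tau)+\kappa\varphi(\Lambda\tau),
\]
with $\varphi(0)=0$. Writing $y=\xi/\tau$ and $\beta=1-1/\Lambda$, we have
\[
\varphi'=\frac{y^2}{\xi}\varphi,\qquad
\Phi=(1+\kappa e^{\beta y})\varphi\geq\kappa^{1/2}e^{\beta y/2}\varphi.
\]
Since $y^2e^{-\beta y/2}$ is bounded, there is a constant $C_2\geq1$ such that the
choice $\xi=C_2\kappa^{-1/2}$ gives
\begin{equation}\label{eq:sub}
\varphi'(\tau)\leq\frac r{10}\Phi(\tau)\qquad\forall\tau>0.
\end{equation}

We now fix the parameters. Let $R=\lambda^{3/2}\xi$. As $\kappa R\leq C\kappa^{1/2}$,
we can fix $\kappa\leq1/8$ so that (\ref{eq:crude}) implies
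\[
\kappa|P_{n+1}|\leq1/8.
\]
Then $\Phi\leq9/8$. Let $\chi=r\varphi(1/8)/20$, and note that $\chi<r/1000$. Fix
$K\geq R/c_*$ large, and then $\delta$ small, so that proposition
\ref{prop:cascade} applies and the right hand side of (\ref{eq:pendulum}) is at
most $\chi$.

Let $h(\tau)=\chi(1+\min\{8\tau,1\})$, so that $\chi\leq h\leq2\chi$. We claim that
for each $n<M$, in the clock of shell $n$,
\begin{equation}\label{eq:barrier}
P_n>\varphi-h\qquad\text{on }[0,R].
\end{equation}
We argue by downward induction on $n$. The inequality is true at $\tau=0$. If it
fails, then at the first time $\tau$ of equality
\begin{equation}\label{eq:touch}
\frac{dP_n}{d\tau}\leq\varphi'(\tau)-h'(\tau),
\end{equation}
where $h'$ is the left derivative. There are two cases.

Suppose that $n=M-1$ or $\tau\geq\xi$. If $n=M-1$, then
$\vartheta_n\in[7/8-2\chi,17/8]$. Otherwise
$\vartheta_n\in[e^{-1}-1/8-2\chi,9/8]$. In both events $\sin\vartheta_n\geq1/5$. So
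by (\ref{eq:pendulum}) and (\ref{eq:sub})
\[
\frac{dP_n}{d\tau}\geq\frac r5-\chi>\frac{9r}{80}\geq\varphi'(\tau),
\]
which contradicts (\ref{eq:touch}).

Suppose instead that $n<M-1$ and $\tau<\xi$. By (\ref{eq:omega}), the clock of shell
$n+1$ shows a time between $\Lambda\tau$ and $R$. The induction hypothesis gives
$P_{n+1}\geq\varphi(\Lambda\tau)-2\chi$. Hence
$\Phi-4\chi\leq\vartheta_n\leq9/8$, and
$\sin\vartheta_n\geq\sin\Phi-4\chi\geq\Phi/2-4\chi$. By (\ref{eq:pendulum}) and
(\ref{eq:sub}),
\[
\frac{dP_n}{d\tau}-\varphi'+h'\geq\frac{2r}{5}\Phi-5\chi+h'.
\]
For $\tau\leq1/8$ this is positive because $h'=8\chi$. For $\tau>1/8$ it is positive
because $\frac{2r}5\Phi\geq\frac{2r}{5}\varphi(1/8)=8\chi$. Again
(\ref{eq:touch}) is contradicted.

So (\ref{eq:barrier}) holds. At $\tau=R$ it gives $P_n\geq e^{-1}-2\chi\geq1/3$.
\end{proof}

\medskip
\begin{proof}[Proof of theorem \ref{th:main}]
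Take the parameters of lemma \ref{lem:domino}. We denote the dependence on the
order of truncation by a superscript, and write $T^M=t^M_M$. By (\ref{eq:P1}),
(\ref{eq:omega}) and lemma \ref{lem:compact}, there is a subsequence along which
$T^M\to T$, $t^M_n\to t_n$ and $e^M_n\to e_n$ for every $n$, and the approximations
with $\theta=0$ converge. We keep this subsequence, and set $\omega_n=k_ne_n$. Then
$\omega_n\geq k_n^{1/2}$, and $t_n$ increases strictly to $T<\infty$.

Given any angles $\theta^M\in[-1,1]$, lemma \ref{lem:compact} provides a limit
solution along a further subsequence. It satisfies the required energy
inequality. The approximations do not depend on the angle before $T^M$, so all
these limits coincide on $[0,T]$.

By (\ref{eq:P2}) and (\ref{eq:reg}), every $H^m$ norm that is finite at time zero is
bounded on $[0,t_n^M]$, uniformly in $M$. On the other hand
$k_nb_n(t_n)=\omega_n\to\infty$. This proves (ii). With $m=2$, it also allows us to
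pass to the limit in the energy equality on compact subsets of $[0,T)$.

By (\ref{eq:P4}), $\sum_{j<M}(\eps e^M_j/4)^2\leq4$, so $e_j\to0$. By lemma
\ref{lem:tail}, each limit satisfies $E_j(t)\leq2C_*e_j^2$ for
$t<T+c_*/\omega_j$. Its components are continuous, so it is continuous in $H$ at
every $t\leq T$. The energy equality extends to $[0,T]$, and (i) is proved.

Recall that $k_0=\omega_0=1$. The function
\[
\theta\mapsto K\int_{T^M}^{T^M+R/K}v^M_0\,dt
\]
is continuous on $[-1,1]$. By (\ref{eq:fall}) it takes every value
$y\in[-1/3,1/3]$. Given such a $y$, choose $\theta^M$ for which it equals $y$. The
limit solution satisfies $K\int_T^{T+R/K}v_0\,dt=y$. Different values of $y$ give
different solutions, so we have a continuum.

Finally let $X^{\pm}$ be limits with $\theta^M=\pm1$, and add them to the family.
They satisfy (\ref{eq:fall}) for every $n$, with $T$ in place of $t_M$. Since
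$\omega_n\to\infty$, they are different on every interval $(T,T+h)$. The case $n=0$
gives $\sup_t|v^+_0-v^-_0|\geq2/(3R)$, and (iii) is proved.
\end{proof}

\medskip
For the last proof we recall a definition and a theorem from \cite{Tao}. Let
$\mathcal B(u_1,u_2)$ be the Leray projection of
$-\frac12(u_1\cdot\nabla u_2+u_2\cdot\nabla u_1)$. An \emph{averaged Euler operator}
is given by
\[
\langle\widetilde B(u_1,u_2),u_3\rangle=
\mathbb E\,\langle\mathcal B(T_1u_1,T_2u_2),T_3u_3\rangle.
\]
Here each $T_l$ is the composition of a random real Fourier multiplier of order
zero, a random rotation and a random dilation. The dilation factors are bounded
above and below, and the products of the symbol seminorms of the three multipliers
have finite expectation.

Let $\eps_0>0$ be a small enough absolute constant and $\mu=1+\eps_0$. For a field
$\phi$ put $\phi_n(y)=\mu^{3n/2}\phi(\mu^ny)$. Theorem 3.2 of \cite{Tao} states that
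every finite linear combination of the forms
\begin{equation}\label{eq:cascadeform}
\sum_{n\in\mathbb Z}\mu^{5n/2}\langle u_1,\phi^1_n\rangle\langle u_2,\phi^2_n\rangle
\langle u_3,\phi^3_n\rangle
\end{equation}
defines an averaged Euler operator. In (\ref{eq:cascadeform}) the $\phi^l$ are real
divergence free Schwartz fields, with Fourier support in the annulus
$\{1-2\eps_0\leq|\xi|\leq1+2\eps_0\}$.

As usual, a Leray-Hopf solution of the averaged equation is a distributional
solution, weakly continuous in $L^2$, which satisfies (\ref{eq:energy}) for $s=0$
and almost every $s$, with $\nu=1$ and dissipation $\|(-\Delta)^{\alpha/2}u\|^2$.

\medskip
\begin{proof}[Proof of theorem \ref{th:averaged}]
Let $\lambda=\mu^{5/2}$ and $\gamma=4\alpha/5<1$, and let $B^0$ and $\delta$ be given
by theorem \ref{th:main}. As in \cite{Tao}, choose four balls $D_i$ in
$\{1<|\xi|\leq1+\eps_0/2\}$ such that the eight balls $\pm D_i$ are disjoint. Choose
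real divergence free Schwartz fields $\psi^i$, of norm one in $L^2$, with Fourier
support in $D_i\cup-D_i$.

For $n\geq0$ let $H^i_n$ be the space of real divergence free $L^2$ fields with
Fourier support in $\mu^n(D_i\cup-D_i)$. These spaces are orthogonal, and
$\psi^i_n\in H^i_n$. The operator $A=(-\Delta)^{\alpha}$ satisfies
$k_n^{\gamma}\leq A\leq2k_n^{\gamma}$ on $H^i_n$. So we are in the setting of
(\ref{eq:abstract}).

Extend (\ref{eq:B0}) to all $n\in\mathbb Z$, and consider the symmetric bilinear
operator obtained by polarizing $\sum_{n,i}B^{0,i}_n(X)\psi^i_n$. Each of its terms
involves at most two consecutive shells, and both $\psi^i_0$ and $\psi^i_1$ have
Fourier support in the annulus above. Hence its trilinear form is a finite linear
combination of forms (\ref{eq:cascadeform}), and it is an averaged Euler operator.

Now apply to each of the three arguments a smooth real radial multiplier, equal to
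$1$ for $|\xi|\geq1$ and to $0$ for $|\xi|\leq(1+\eps_0/2)/\mu$. This multiplier can
be absorbed in the $T_l$, and it removes exactly the terms with a negative index.
We obtain a symmetric averaged Euler operator $\widetilde B$ with
\[
\widetilde B(u,u)=\sum_{n\geq0}\sum_iB^{0,i}_n(X)\psi^i_n.
\]
By (\ref{eq:cancel}), $\langle\widetilde B(u,u),u\rangle=0$ on $H^{10}_{\rm df}$. For
$u\in L^2$ the series converges in the Sobolev space $H^{-5/2}(\R^3)$.

Let $\Pi$ be the orthogonal projection of $L^2$ onto the sum $H$ of the $H^i_n$.
Consider the set of $u_0\in H^{10}_{\rm df}$ such that $x=\delta\,\Pi u_0$ satisfies
$\|x-\psi^b_0\|_{H^2}<\delta$, in the norm of section 2. This set is open because
$k_n^2=\mu^{5n}$, and it contains the Schwartz field $\psi^b_0/\delta$. For such an
$x$ and $\nu=\delta$, theorem \ref{th:main} gives a continuum of Leray-Hopf
solutions $\tilde u$ of (\ref{eq:abstract}). The fields
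\[
u(t)=\delta^{-1}\tilde u(t/\delta)+e^{-t(-\Delta)^{\alpha}}(u_0-\Pi u_0)
\]
are distinct, and their two summands are orthogonal. The second summand does not
enter $\widetilde B$ and satisfies the energy equality. Hence they are Leray-Hopf
solutions of the averaged equation with initial condition $u_0$.
\end{proof}

\end{document}
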